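\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lim}{Lim}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\epsilon_\star}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
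\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ug}{\underline{\mathfrak g}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}

\title[Integrability exponents of characters]
{Exact integrability exponents for characters of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The character of an admissible representation of a real reductive group is a locally integrable function. Glazer, Gordon, and Hendel asked for which $p$ it is locally $L^p$, and what the threshold reveals about the representation. We determine the threshold for every real or complex reductive group and every representation of finite length. It is the minimum, over semisimple elements $s$, of the dimension of a minimal parabolic subalgebra of the derived centralizer of $s$, divided by the order of the pole of the character at $s$. Near the identity we bound these orders in terms of the wave front set, with equality at hyperbolic elements. For irreducible representations, this gives closed formulas for the threshold at the identity on all complex groups, and for the global threshold on $\GL_n(\R)$ and $\GL_n(\C)$. It also shows that the threshold detects the generic representations of a simple group. In the course of the proof we compute the wave front sets of all Jacquet modules, answering a question of Gourevitch and Sahi.
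\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Harish-Chandra characters}

Let $G$ be the group of real points of a connected reductive algebraic group over $\R$, and let $\fg$ be its Lie algebra. Complex groups are included by restriction of scalars. Let $\pi$ be an admissible representation of $G$ of finite length. By Harish-Chandra's regularity theorem \cite{HC65}, the character of $\pi$ is a locally integrable function $\theta_\pi$, analytic on the regular semisimple set. Glazer, Gordon, and Hendel \cite{GGH} introduced the \emph{integrability exponent}
\[
 \eps(\pi)=\sup\{\epsilon\geq0:\theta_\pi\in L^{1+\epsilon}_{\mathrm{loc}}(G)\},
\]
together with its local version $\eps(\pi;x)$, for which integrability is required only near a point $x\in G$. They asked for the value of this exponent, and for the information it carries about $\pi$ \cite[Question~1.1]{GGH}.

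The answer involves two integers attached to a semisimple element $s\in G$. Let $\fg_s$ be the centralizer of $s$ in $\fg$. The \emph{order} $d_s(\pi)$ is the least integer $d\geq0$ such that
\begin{equation}\label{eq:order}
 \theta_\pi(s\exp tY)=O(t^{-d}),\qquad t\to0^+,
\end{equation}
for each regular semisimple element $Y$ of $\fg_s$. No uniformity in $Y$ is required. The order can be read off from the numerators in the character formula; see \eqref{eq:order-numerator}. For a real reductive Lie algebra $\fl$, put
\[
 \kappa(\fl)=\text{the dimension of a minimal parabolic subalgebra of }[\fl,\fl].
\]
Throughout, a fraction with denominator zero is read as $+\infty$.

\begin{theorem}[Integrability criterion]\label{thm:criterion}
Let $1\leq p<\infty$. Then $\theta_\pi\in L^p_{\mathrm{loc}}(G)$ if and only if
\begin{equation}\label{eq:criterion}
 p\,d_s(\pi)<\kappa(\fg_s)
\end{equation}
for every semisimple $s\in G$ with $d_s(\pi)>0$. In particular,
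\begin{equation}\label{eq:main}
 1+\eps(\pi)=\min_{s}\frac{\kappa(\fg_s)}{d_s(\pi)}.
\end{equation}
Likewise, $\theta_\pi$ is $L^p$ near a semisimple element $x$ if and only if \eqref{eq:criterion} holds for all such $s$ in some neighborhood of $x$.
\end{theorem}

Thus the exponent takes only finitely many values on a given group. When it is finite, it is rational and integrability fails at the endpoint.

For example, let $\pi$ be a principal series representation of $\mathrm{SL}_2(\R)$. Near the identity, $|\theta_\pi(\exp Y)|$ is comparable to $|\det Y|^{-1/2}$ where $\det Y<0$, and it vanishes where $\det Y>0$. Here $d_1(\pi)=1$ and $\kappa(\fg)=2$, so the threshold is $p=2$. Homogeneity alone would suggest $p=3$. The smaller value is caused by the behavior near the nonzero nilpotent elements, and this is the origin of $\kappa$ in general.

Glazer, Gordon, and Hendel proved, over every local field of characteristic zero, that $\eps(\pi)\geq2/h$, where $h$ is the largest Coxeter number of an irreducible factor of the absolute root system \cite[Theorem~B]{GGH}. They expressed the exponent of the Fourier transform of a stable Richardson nilpotent orbital integral as a log canonical threshold, and they computed it for $\mathfrak{gl}_n$ \cite[Theorems~A and~C]{GGH}. Their exact result for general irreducible characters concerns $\GL_n$ over a non-Archimedean field \cite[Theorem~D]{GGH}. Over non-Archimedean fields, Tsai \cite[Section~3]{Tsai} used Shalika germs to obtain a sufficient condition, of the same shape as \eqref{eq:criterion}, for Fourier transforms of nilpotent orbital integrals. In that setting a character is locally a finite combination of such Fourier transforms. Over $\R$, the corresponding expansion of Barbasch and Vogan \cite{BV} is only asymptotic, and its leading term need not dominate the character near the root hyperplanes.

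\subsection{Wave front sets and Jacquet modules}

From now on in this introduction, $\pi$ is irreducible. We identify $\fg$ with $\fg^*$ by an invariant form. The \emph{wave front set} $\WF(\pi)\subset\fg$ is the fiber at $1$ of the wave front set of the distribution $\theta_\pi$, with $0$ included. It is a closed union of nilpotent orbits. For a representation of finite length, we take the union over its irreducible constituents.

For a semisimple $Z\in\fg$, let $\fg_Z$ be its centralizer. We call $Z$ \emph{hyperbolic} if it lies in the Lie algebra of an $\R$-split torus. The centralizers of hyperbolic elements are the Levi subalgebras of the real parabolic subalgebras.

\begin{theorem}[Orders near the identity]\label{thm:orders}
For every semisimple $Z\in\fg$ sufficiently close to $0$,
\begin{equation}\label{eq:orders}
 d_{\exp Z}(\pi)\leq\tfrac12\dim\bigl(\WF(\pi)\cap\fg_Z\bigr),
\end{equation}
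with equality if $Z$ is hyperbolic. Consequently,
\begin{equation}\label{eq:two-sided}
 \min_{Z\text{ semisimple}}\frac{2\kappa(\fg_Z)}{\dim(\WF(\pi)\cap\fg_Z)}
 \leq 1+\eps(\pi;1)\leq
 \min_{Z\text{ hyperbolic}}\frac{2\kappa(\fg_Z)}{\dim(\WF(\pi)\cap\fg_Z)}.
\end{equation}
\end{theorem}

The equality comes from the study of Jacquet modules, which also gives the following result. Let $V$ be the Harish-Chandra module of $\pi$. For a parabolic subgroup $P=MU$ of $G$, let $\pi_P$ be a representation of $M$ with Harish-Chandra module $V/\fu V$.

\begin{theorem}[Wave front set of a Jacquet module]\label{thm:jacquet}
For every parabolic subgroup $P=MU$ of $G$,
\[
 \WF(\pi_P)=\WF(\pi)\cap\fm.
\]
\end{theorem}

Gourevitch and Sahi proved this identity for quasi-split groups under additional hypotheses, and asked whether it holds in general \cite[Sections~1.1 and~4.5]{GS}.

\subsection{Complex groups and general linear groups}

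Let $F$ be $\R$ or $\C$, let $\mathbf G$ be a connected reductive group over $F$, and let $G=\mathbf G(F)$. Write $\ug$ for the Lie algebra of $\mathbf G(\C)$, so that $\fg\subset\ug$. There is a unique nilpotent $\mathbf G(\C)$-orbit $\cO_\pi\subset\ug$ which meets $\WF(\pi)$ and whose closure contains $\WF(\pi)$. For a split group, the two sides of \eqref{eq:two-sided} agree whenever $\WF(\pi)$ is as large as $\cO_\pi$ allows.

\begin{theorem}[The exponent in terms of a nilpotent orbit]\label{thm:split}
Suppose that $F=\C$, or that $F=\R$, $\mathbf G$ is split, and $\WF(\pi)=\overline{\cO}_\pi\cap\fg$. Then
\begin{equation}\label{eq:split}
 1+\eps(\pi;1)=\min_{\fl}
 \frac{\dim_\C[\fl,\fl]+\rank[\fl,\fl]}{\dim_\C(\overline{\cO}_\pi\cap\fl)},
\end{equation}
where $\fl$ runs over the Levi subalgebras of $\ug$. If all simple factors of $\ug$ are of type $A$, $C$, $D$, or $E_6$, then also $\eps(\pi)=\eps(\pi;1)$.
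\end{theorem}

The orbit is not assumed to be Richardson. For the complex group of type $G_2$, the nonzero nilpotent orbits have dimensions $6,8,10,12$, and \eqref{eq:split} gives $\eps(\pi;1)=1,1,\frac35,\frac13$, respectively. In type $A$ the minimum can be written out.

\begin{theorem}[General linear groups]\label{thm:gln}
Let $\pi$ be an irreducible representation of $\GL_n(\R)$ or $\GL_n(\C)$. Let $\nu_1\geq\cdots\geq\nu_\ell$ be the Jordan type of $\cO_\pi$, and put $n_k=\nu_1+\cdots+\nu_k$. Then
\begin{equation}\label{eq:gln}
 \eps(\pi)=\eps(\pi;1)=\min_{1\leq k\leq\ell}
 \frac{\sum_{j=1}^k j\nu_j-1}{\binom{n_k}{2}-\sum_{j=1}^k(j-1)\nu_j}.
\end{equation}
\end{theorem}

The right-hand side is the number found in \cite[Theorems~C and~D]{GGH}. Hence their formula for $\eps(\pi;1)$ holds over every local field of characteristic zero.

Our last result identifies the representations for which the bound $2/h$ is attained. We call $\pi$ \emph{generic} if $G$ is quasi-split and $\pi$ has a nondegenerate Whittaker functional. By theorems of Kostant \cite{Kostant} and Vogan \cite{Vogan78}, this happens exactly when $\cO_\pi$ is the regular nilpotent orbit.

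\begin{theorem}[Characterization of generic representations]\label{thm:generic}
Suppose that $[\ug,\ug]$ is simple, with Coxeter number $h$. If $\pi$ is generic, then $\eps(\pi)=2/h$. Otherwise $\eps(\pi)\geq2/(h-1)$.
\end{theorem}

For $n\geq3$, the Jordan type $(n-1,1)$ in \eqref{eq:gln} shows that the second bound cannot be improved in general.

\subsection{Proof strategy and organization}

The Weyl integration formula turns $\int|\theta_\pi|^p$ into integrals over Cartan subalgebras. Each integrand has three factors: a power of the numerator of the character, a power of the product of the positive roots, and a normalized orbital integral. We cut a Cartan subalgebra into sectors on which the roots are ordered by size. On a sector, the vanishing of the numerator and of the orbital integral along a whole chain of faces can be factored out at once, and the integral is bounded by that of a monomial. This proves that \eqref{eq:criterion} is sufficient.

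For necessity, we restrict the character to a Slodowy slice at a nilpotent element of $\fg_s$ whose orbit has the largest possible dimension. The contraction of this slice has Jacobian $t^{\kappa(\fg_s)}$. The point is that the slice meets an open set of conjugacy classes from \emph{every} Cartan subalgebra. Since the numerator is analytic across the imaginary root hyperplanes, the slice detects the full order of the pole.

The inequality \eqref{eq:orders} follows from a scaling argument in the manner of \cite{BV}. For the equality, we must rule out cancellation in the numerator. On the split torus, the character is the generating series of the weight multiplicities of the Casselman--Jacquet module, so it suffices to show that this module is large in the directions of $\fg_Z$. We do so by degenerating the associated variety of $\pi$. The idea of using this degeneration appears in \cite{GS}, where it rests on the nearby cycle description of Emerton, Nadler, and Vilonen \cite{ENV} and on a theorem of Ginzburg \cite{Ginzburg}. We give a direct algebraic argument which applies to every parabolic subgroup of every $G$.

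Sections~\ref{sec:slices} and~\ref{sec:cartan} contain the facts about nilpotent orbits, characters, and orbital integrals that lead to the proof of Theorem~\ref{thm:criterion} in Section~\ref{sec:criterion}. The degeneration and Theorem~\ref{thm:jacquet} are treated in Section~\ref{sec:jacquet}. Theorem~\ref{thm:orders} is proved in Section~\ref{sec:orders}, and the explicit formulas are derived in Section~\ref{sec:explicit}.

\subsection*{Notation}
For a real reductive Lie algebra $\fl$, let $\fl'=[\fl,\fl]$. Let $N(\fl)$ be the number of positive roots of $\fl_\C$, and let $n(\fl)$ be the dimension of the nilradical of a minimal parabolic subalgebra of $\fl'$. Then
\begin{equation}\label{eq:kappa}
 \kappa(\fl)=\dim\fl'-n(\fl)=\rank\fl'_\C+2N(\fl)-n(\fl).
\end{equation}
An element is called regular if it is regular semisimple. Nilpotent elements of $\fl$ are understood to lie in $\fl'$. Dimensions of subsets of real Lie algebras are real dimensions. The symbols $\lesssim$ and $\asymp$ denote inequality and equivalence up to positive constants independent of the running variables.

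\section{Nilpotent orbits and Slodowy slices}\label{sec:slices}

Let $\fl$ be a real reductive Lie algebra, and let $L$ be its connected group of inner automorphisms. There are finitely many nilpotent $L$-orbits. Each of them meets the nilradical of a given minimal parabolic subalgebra, and by Richardson's theorem the largest of their dimensions is $2n(\fl)$. We refer to \cite{CM} for nilpotent orbits and to \cite[Section~3.7]{CG} for transversal slices.

\subsection{Homogeneous distributions}

Let $E\in\fl$ be nilpotent, with orbit $\cO$. Complete it to an $\mathfrak{sl}_2$-triple $(E,H,E^-)$, taking $H=E^-=0$ if $E=0$. Put
\[
 S=E+\ker\ad E^-,\qquad
 \gamma_t=t\exp\bigl(-\tfrac12\log t\,\ad H\bigr),\quad t>0.
\]
The slice $S$ is transversal to $\cO$ at $E$ and has complementary dimension. The action map $L\times S\to\fl$ is a submersion. The map $\gamma_t$ fixes $E$ and acts on $\ker\ad E^-$ with eigenvalues $t^{1+k_i/2}$, where the $k_i$ are the highest weights of the $\mathfrak{sl}_2$-module $\fl$. Thus it contracts $S$ to $E$ as $t\to0$. Since $\sum(k_i+1)=\dim\fl$,
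\begin{equation}\label{eq:jacobian}
 \det(\gamma_t|_S)=t^{\dim\fl-\frac12\dim\cO}.
\end{equation}

We say that a distribution $T$ on $\fl$ has \emph{weight} $d$ if $T(\phi(\cdot/c))=c^dT(\phi)$ for all $c>0$ and all test functions $\phi$. Equivalently, $T$ is homogeneous of degree $d-\dim\fl$ as a generalized function. The next lemma is due to Barbasch and Vogan \cite[Section~3]{BV}; we recall the short proof.

\begin{lemma}[Weight and support]\label{lem:weight}
Let $T\neq0$ be an $L$-invariant distribution of weight $d$ supported on the nilpotent cone. Then $d\leq\frac12\dim\supp T\leq n(\fl)$.
\end{lemma}

\begin{proof}
Let $\cO$ be an orbit of largest dimension in $\supp T$, and let $S$ be the slice at a point $E\in\cO$. The pullback of $T$ to $L\times S$ has the form $1\otimes T_S$, with $\supp T_S=S\cap\supp T$. Since $\cO$ is open in $\supp T$, the point $E$ is isolated in this set. The set is stable under the contractions $\gamma_t$, so it equals $\{E\}$. Thus $T_S$ is a nonzero combination of derivatives of the delta function at $E$.

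By invariance and homogeneity, $T_S\circ\gamma_t=t^{d-\dim\fl}T_S$. By \eqref{eq:jacobian}, the delta function has degree $\frac12\dim\cO-\dim\fl$ under $\gamma_t$, and differentiation lowers the degree. Hence $d\leq\frac12\dim\cO$.
\end{proof}

\subsection{Approximation from a Cartan subalgebra}

Let $\fh$ be a Cartan subalgebra of $\fl$. A root is \emph{real} if it takes real values on $\fh$. By a \emph{real chamber} we mean a connected component of the complement in $\fh$ of the kernels of the real roots. If there are no real roots, $\fh$ is the only real chamber.

\begin{lemma}[Approximation of nilpotent elements]\label{lem:approx}
Suppose that $\fl$ is semisimple, and let $C$ be a real chamber in any Cartan subalgebra $\fh$. Every nilpotent element of $\fl$ is a limit of $L$-conjugates of regular elements of $C$.
\end{lemma}

\begin{proof}
The reflections in the real roots are induced by elements of $L$, and the group they generate is transitive on the real chambers. It is therefore enough to approximate by conjugates of regular elements of $\fh$.

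Let $\fm$ be the centralizer of the split part of $\fh$. It is the Levi factor of a real parabolic subalgebra $\fm\oplus\fu$, and $\fh\cap\fm'$ is a compact Cartan subalgebra of $\fm'$. Every nilpotent element of $\fl$ is conjugate to some $E_1+E_2$, where $E_1\in\fm'$ is nilpotent and $E_2\in\fu$. Complete $E_1$ to an $\mathfrak{sl}_2$-triple in $\fm'$. For $\eta>0$ the element $E_1-\eta E_1^-$ is elliptic, so an inner automorphism of $\fm$ carries it into $\fh\cap\fm'$. Letting $\eta\to0$ and perturbing within $\fh$, we find $X_k\in\fm$, conjugate to regular elements of $\fh$, with $X_k\to E_1$. Since $\ad X_k$ is invertible on $\fu$, the element $X_k+E_2$ is conjugate to $X_k$ under $\exp\ad\fu$. These elements tend to $E_1+E_2$.
\end{proof}

\section{Characters and orbital integrals on a Cartan subalgebra}\label{sec:cartan}

We first recall the local form of a character. We then bound from below the order to which a normalized orbital integral vanishes at a singular point. For a Cartan subalgebra $\fh$ of $\fl$, let $\varpi$ denote the product of a system of positive roots of $\fh$ in $\fl_\C$.

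\subsection{Descent of the character}

Fix a semisimple $x\in G$, and put
\[
 \fl=\fg_x,\qquad u(Y)=\theta_\pi(x\exp Y),\quad Y\in\fl.
\]
The function $u$ is $L$-invariant. The map
\begin{equation}\label{eq:submersion}
 G\times\fl\to G,\qquad (g,Y)\mapsto gx\exp(Y)g^{-1},
\end{equation}
has differential $(X,Y)\mapsto(\Ad x^{-1}-1)X+Y$ at $(1,0)$, which is surjective. It pulls $\theta_\pi$ back to $1\otimes u$. Hence $\theta_\pi$ is $L^p$ near $x$ if and only if $u$ is $L^p$ near $0$.

We use the following theorem of Harish-Chandra \cite{HC65}; see also \cite[Chapter~X]{Knapp}. On a Cartan subgroup, the product of the character with the Weyl denominator extends analytically across the walls of all non-real roots, and is locally an exponential polynomial. The factors of the denominator that come from roots outside $\fl$ do not vanish at $x$. Thus, for each Cartan subalgebra $\fh\subset\fl$ and each real chamber $C\subset\fh$, there is a function $A_C$, analytic on a neighborhood of $0$ in $\fh$, such that
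\begin{equation}\label{eq:numerator}
 u(X)=\frac{A_C(X)}{\varpi(X)}
 \qquad\text{for all small regular }X\in C.
\end{equation}
There are finitely many pairs $(\fh,C)$ up to conjugacy, and
\begin{equation}\label{eq:order-numerator}
 d_x(\pi)=\max\Bigl\{0,\;N(\fl)-\min_{\fh,C}\ord_0A_C\Bigr\}.
\end{equation}

\subsection{Vanishing of orbital integrals}

For $\phi\in C_c^\infty(\fl)$ and regular $X\in\fh$, put
\[
 I_\phi(X)=\int_{L/Z_L(\fh)}\phi(gX)\,\mathrm dg,\qquad
 \psi_\phi=\varpi I_\phi.
\]
We need two further results of Harish-Chandra; see \cite{HC57} and \cite[Part~I, Section~3]{Varadarajan}. First, $\psi_\phi$ and all its derivatives are bounded on the regular set of $\fh$. In particular, if $\sigma$ is an open convex cone of regular elements, then $\psi_\phi|_\sigma$ extends smoothly to $\overline\sigma$. Second, if $Z\in\fh$ and $\fm=\fl_Z$, then on the regular elements near $Z$ the function $I_\phi$ agrees with the orbital integral, taken in $\fm$, of some element of $C_c^\infty(\fm)$.

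\begin{lemma}[Order of vanishing]\label{lem:orbital}
Let $\sigma$ be as above, let $Z\in\overline\sigma$, and put $\fm=\fl_Z$. The extension of $\psi_\phi|_\sigma$ vanishes at $Z$ to order at least $N(\fm)-n(\fm)$.
\end{lemma}

\begin{proof}
For $Y\in\sigma$ we have $Z+tY\in\sigma$ and $|\varpi(Z+tY)|\asymp t^{N(\fm)}$ as $t\to0^+$. Since $\sigma$ is open, it suffices to prove that
\[
 I_\phi(Z+tY)=O(t^{-n(\fm)})
\]
for each fixed $Y\in\sigma$. Passing to $\fm$ and translating by its central element $Z$, we may assume that $\fm=\fl$ and $Z=0$. Write $N=N(\fl)$.

For every $\phi$, the function $t^NI_\phi(tY)$ is smooth on $[0,1]$. Let $j$ be the least order of vanishing of these functions at $0$, as $\phi$ varies. If $j\geq N$, we are done. Otherwise,
\[
 T(\phi)=\lim_{t\to0^+}t^{N-j}I_\phi(tY)
\]
is a nonzero positive functional, hence a Radon measure. It is invariant and has weight $N-j$. Every invariant polynomial without constant term tends to zero at $tY$, so $T$ is supported on the nilpotent cone. Lemma~\ref{lem:weight} gives $N-j\leq n(\fl)$, which is the required bound.
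\end{proof}

\section{The integrability criterion}\label{sec:criterion}

We keep the notation $x$, $\fl$, $u$ of the preceding section.

\subsection{Necessity}

\begin{proposition}\label{prop:necessity}
If $\theta_\pi$ is $L^p$ near $x$ and $d=d_x(\pi)>0$, then $pd<\kappa(\fl)$.
\end{proposition}

\begin{proof}
Let $B$ be an open ball about $0$ in $\fl$ on which $u$ is $L^p$, and let $\fz$ be the center of $\fl$. Write $N=N(\fl)$. By \eqref{eq:order-numerator}, there is a pair $(\fh,C)$ with $\ord_0A_C=N-d$. Expand
\begin{equation}\label{eq:expansion}
 A_C(Z+tX)=t^bA_b(Z,X)+O(t^{b+1}),
 \qquad Z\in\fz,\quad X\in\fh\cap\fl',
\end{equation}
with $A_b\not\equiv0$. Then $b\leq N-d$. The function $A_b$ is analytic in $Z$ and polynomial in $X$, and the remainder is uniform for small $Z$ and bounded $X$.

Choose a nilpotent $E\in\frac12B$ whose orbit has dimension $2n(\fl)$. Let $S$ be the slice at $E$ in $\fl'$. The set $L\cdot S$ is an open invariant neighborhood of $E$ in $\fl'$. By Lemma~\ref{lem:approx}, it contains a nonempty open set of regular elements of $C\cap\fl'$. Since $A_b$ is analytic, we can choose $X_0$ in this open set and a small $Z_0\in\fz\cap\frac12B$ such that $A_b(Z_0,X_0)\neq0$. Let $Y_0\in S$ be conjugate to $X_0$.

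Every $Y\in S$ near $Y_0$ is conjugate to some $X\in C\cap\fl'$ near $X_0$, and then $\gamma_tY$ is conjugate to $tX$. Let $\Omega$ be a sufficiently small compact neighborhood of $(Z_0,Y_0)$ in $\fz\times S$. By \eqref{eq:numerator} and \eqref{eq:expansion},
\[
 |u(Z+\gamma_tY)|\gtrsim t^{b-N}\geq t^{-d},
 \qquad (Z,Y)\in\Omega,
\]
for all small $t>0$. By \eqref{eq:jacobian}, the set $\Omega_t=\{Z+\gamma_tY:(Z,Y)\in\Omega\}$ has measure $t^{\kappa(\fl)}|\Omega|$ in $\fz+S$. Therefore
\begin{equation}\label{eq:slice-lower}
 \int_{\Omega_t}|u|^p\gtrsim t^{\kappa(\fl)-pd}.
\end{equation}

On the other hand, $Z_0+E\in B$, and $L\times(\fz+S)\to\fl$ is a submersion. By invariance and Fubini's theorem, the restriction of $u$ to $\fz+S$ is $L^p$ on a neighborhood of $Z_0+E$. If $\Omega$ is small enough, this neighborhood contains $\Omega_t$ for all small $t$. Since $|\Omega_t|\to0$, the left-hand side of \eqref{eq:slice-lower} tends to zero. Hence $\kappa(\fl)>pd$.
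\end{proof}

\subsection{Division along a chain of faces}

For sufficiency we use the sector coordinates of Hepp \cite{Hepp}. They play the role of the resolution of the root arrangement in \cite{GGH}. The substitution
\begin{equation}\label{eq:sector}
 x_i=y_iy_{i+1}\cdots y_m,\qquad 1\leq i\leq m,
\end{equation}
maps the box $Q=[0,1]^{m-1}\times[0,\delta]$ onto the sector $0\leq x_1\leq\cdots\leq x_m\leq\delta$, with Jacobian $\prod_ky_k^{k-1}$. Let $F_k$ be the face $x_1=\cdots=x_k=0$ of the cube $[0,\delta]^m$.

\begin{lemma}[Simultaneous division]\label{lem:division}
Let $g$ be smooth on $[0,\delta]^m$. Suppose that, for each $k$, it vanishes to order at least $b_k\in\Z_{\geq0}$ at every point in the relative interior of $F_k$. Then
\[
 |g(x)|\lesssim\prod_{k=1}^my_k^{b_k},\qquad y\in Q.
\]
\end{lemma}

\begin{proof}
By continuity, the vanishing holds on all of $F_k$. Put $\tilde g(y)=g(x)$. The distance from $x$ to $F_k$ is $O(y_k)$, so $\tilde g=O(y_k^{b_k})$. Hence $\partial_k^j\tilde g=0$ on $\{y_k=0\}$ for $j<b_k$. These conditions persist after differentiation in the other variables. Applying Taylor's formula with integral remainder in $y_1,\ldots,y_m$ in turn, we obtain
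\[
 |\tilde g(y)|\leq\sup_Q\bigl|\partial_1^{b_1}\cdots\partial_m^{b_m}\tilde g\bigr|
 \prod_{k=1}^m\frac{y_k^{b_k}}{b_k!}.\qedhere
\]
\end{proof}

\subsection{Sufficiency}

\begin{proposition}\label{prop:sufficiency}
Suppose that \eqref{eq:criterion} holds for every semisimple $s$ near $x$ with $d_s(\pi)>0$. Then $\theta_\pi$ is $L^p$ near $x$.
\end{proposition}

\begin{proof}
Let $\phi\in C_c^\infty(\fl)$ be nonnegative, equal to $1$ near $0$, and supported in a small ball. The Weyl integration formula gives
\[
 \int_{\fl}\phi|u|^p=\sum_{\fh}c_\fh\int_{\fh}|u|^p\,|\varpi|\,|\psi_\phi|,
\]
where $\fh$ runs over the Cartan subalgebras up to conjugacy. Each $\psi_\phi$ is supported near $0$, because conjugation preserves the eigenvalues of $\ad Y$ and the central component of $Y$.

Fix $\fh$, and put $m=\dim\fh$. Up to a null set, $\fh$ is a finite union of open simplicial cones on each of which the real and imaginary parts of every root either vanish identically or have constant sign. Let $\sigma$ be one of these cones, with edges $v_1,\ldots,v_m$. It consists of regular elements and lies in a real chamber $C$. For $X=\sum x_iv_i\in\overline\sigma$ and every root $\alpha$,
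\begin{equation}\label{eq:root-size}
 |\alpha(X)|\asymp\sum_{i:\,\alpha(v_i)\neq0}x_i.
\end{equation}
After renumbering the edges, it suffices to prove that
\begin{equation}\label{eq:sector-integral}
 \int_{0\leq x_1\leq\cdots\leq x_m\leq\delta}
 |A_C|^p\,|\varpi|^{1-p}\,|\psi_\phi|<\infty
\end{equation}
for some $\delta>0$ independent of $\phi$.

Let $i(\alpha)$ be the largest $i$ with $\alpha(v_i)\neq0$. By \eqref{eq:root-size}, all points $Z$ in the relative interior of $F_k$ have the same centralizer $\fm_k$ in $\fl$, and its roots are those with $i(\alpha)\leq k$. Write $N_k=N(\fm_k)$. The roots of $\fm_k$ vanish on a subspace of codimension $k$, so \eqref{eq:kappa} gives
\begin{equation}\label{eq:face-kappa}
 k+2N_k-n(\fm_k)\geq\kappa(\fm_k).
\end{equation}
For small $\delta$, the centralizer of $x\exp Z$ in $\fg$ is also $\fm_k$. Let $d_k\leq N_k$ be the largest value of $d_{x\exp Z}(\pi)$ over these points $Z$.

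We now estimate the three factors in the coordinates \eqref{eq:sector}. On the sector we have $|\alpha(X)|\asymp x_{i(\alpha)}$, and hence
\[
 |\varpi|\asymp\prod_ky_k^{N_k}.
\]
If $Z$ is in the relative interior of $F_k$ and $Y\in\sigma$, then $Y$ is regular in $\fm_k$. By \eqref{eq:order} and \eqref{eq:numerator},
\[
 A_C(Z+tY)=\varpi(Z+tY)\,\theta_\pi(x\exp Z\exp tY)=O(t^{N_k-d_k}).
\]
As $Y$ ranges over an open set, $A_C$ vanishes at $Z$ to order at least $N_k-d_k$. Lemmas~\ref{lem:division} and~\ref{lem:orbital} now give
\[
 |A_C|\lesssim\prod_ky_k^{N_k-d_k},\qquad
 |\psi_\phi|\lesssim\prod_ky_k^{N_k-n(\fm_k)}.
\]
Including the Jacobian, the integral in \eqref{eq:sector-integral} is at most a constant times
\[
 \int_Q\prod_ky_k^{e_k-1}\,\mathrm dy,
 \qquad e_k=k+2N_k-n(\fm_k)-pd_k.
\]
If $d_k=0$, then $e_k\geq k>0$. If $d_k>0$, then $e_k\geq\kappa(\fm_k)-pd_k>0$ by \eqref{eq:face-kappa} and the hypothesis. The integral therefore converges.
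\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The set of points near which $\theta_\pi$ is $L^p$ is open. The local statement thus follows from Propositions~\ref{prop:necessity} and~\ref{prop:sufficiency}. This set is also invariant under conjugation, and the closure of every conjugacy class contains a semisimple element. Hence it is all of $G$ once it contains every semisimple element. This proves the global statement. The integers $\kappa(\fg_s)$ and $d_s(\pi)$ are bounded by $\dim\fg$, so the minimum in \eqref{eq:main} exists.
\end{proof}

\section{Degeneration to the Jacquet module}\label{sec:jacquet}

For the rest of the paper, $\pi$ is irreducible, with Harish-Chandra module $V$. Fix a Cartan involution $\vartheta$ preserving the invariant form, the decomposition $\fg=\fk\oplus\fp$, and a maximal abelian subspace $\fa\subset\fp$ with positive chamber $\fa^+$. Let $P_0$ be the corresponding minimal parabolic subgroup and $\fn$ the Lie algebra of its unipotent radical. A bar denotes the opposite nilradical. In this section only, Lie algebras are complexified unless they are called real.

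\subsection{Associated varieties}

Let $\cU=U(\fg)$, with its standard filtration $\cU_m$. The associated variety $\AV(J)$ of a finitely generated module $J$ is the support of $\gr J$ for any good filtration. If a finite-dimensional subspace $J'$ generates $J$, then $\AV(J)$ is the zero set of the symbols of the elements of $\cU$ that annihilate $J'$; see \cite[Section~2.2]{GS}. It follows that, for a Levi subalgebra $\fm$,
\begin{equation}\label{eq:av-restriction}
 \AV(J)\cap\fm\subset\AV\bigl(U(\fm)J'\bigr),
\end{equation}
where the variety on the right is that of an $\fm$-module.

Let $\cV(\pi)$ be the zero set of the symbols of the annihilator of $V$. We use the following known results.

\begin{enumerate}
\item[(a)] There is a finite-dimensional $\fk$-stable subspace $V_0\subset V$ with $V=U(\fn)V_0$ \cite[Section~3.7]{Wallach}.
\item[(b)] The variety $\cV(\pi)$ is the closure of one nilpotent orbit. The variety $\AV(V)$ lies in $\cV(\pi)\cap\fp$, and each of its components has dimension $\frac12\dim\cV(\pi)$. See \cite[Theorem~8.4]{Vogan91}, and \cite{Bjork} for Gabber's equidimensionality theorem.
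\item[(c)] For every nilpotent orbit $\cO$ in $\fg$, we have $\dim(\cO\cap\bar\fn)\leq\frac12\dim\cO$ \cite[Theorem~3.3.7]{CG}.
\item[(d)] A real nilpotent orbit lies in $\WF(\pi)$ if and only if the orbit in $\fp$ attached to it by the Kostant--Sekiguchi correspondence lies in $\AV(V)$. This combines the theorem of Schmid and Vilonen \cite[Theorem~1.4]{SV}, Rossmann's identification of the support of the wave front cycle \cite{Rossmann}, and the compatibility of the correspondence with closure relations \cite{BS}.
\end{enumerate}

The correspondence in (d) is given by the Cayley transform of $\mathfrak{sl}_2$-triples \cite[Chapter~9]{CM}. It is therefore compatible with the inclusion of a $\vartheta$-stable Levi subalgebra. Corresponding orbits lie in the same complex orbit, and the real dimension of the first is twice the complex dimension of the second. By (b) and (d), the dense orbit of $\cV(\pi)$ meets $\WF(\pi)$, and $\WF(\pi)\subset\cV(\pi)$.

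\subsection{Limits of cones}

Let $P=MU$ be a standard parabolic subgroup. It defines a grading $\fg=\bigoplus_j\fg_j$ in which the simple restricted roots outside $\fm$ have degree one. Thus $\fg_0=\fm$, and $\fu=\bigoplus_{j>0}\fg_j$ is generated by $\fg_1$. For $t\in\C^\times$, let $\rho_t$ be the inner automorphism acting on $\fg_j$ by $t^j$. For a Zariski closed cone $W\subset\fg$, let $\Lim_PW$ be the fiber over $t=0$ of the Zariski closure of
\[
 \{(\rho_t\eta,t):\eta\in W,\ t\in\C^\times\}\subset\fg\times\C.
\]
It is a closed cone containing $W\cap\fm$, and it lies in every closed $\rho$-stable set containing $W$.

\begin{lemma}[Dimensions of limits]\label{lem:limits}
\leavevmode
\begin{enumerate}
\item We have $\dim\Lim_PW=\dim W$. If $W$ is equidimensional, so is $\Lim_PW$.
\item The cone $\cV(\pi)\cap\bigl((\fp\cap\fm)+\bar\fu\bigr)$ has dimension at most $\frac12\dim\cV(\pi)$.
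\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that $W$ is irreducible. The closure defining the limit is then irreducible of dimension $\dim W+1$. It contains $(0,0)$, and $t$ is not constant on it. Krull's principal ideal theorem gives the claim.

For (2), note that $\fp\cap\fm$ is spanned by $\fa$ and the elements $X-\vartheta X$ with $X\in\bar\fn\cap\fm$. Hence
\[
 \Lim_{P_0}\bigl((\fp\cap\fm)+\bar\fu\bigr)=\fa+\bar\fn.
\]
The nilpotent elements of $\fa+\bar\fn$ lie in $\bar\fn$. Thus $\Lim_{P_0}$ carries the cone in (2) into $\cV(\pi)\cap\bar\fn$. Now apply (1) and (c).
\end{proof}

\subsection{The degeneration}

Let $\cU=\bigoplus_j\cU_{(j)}$ be the grading induced by that of $\fg$, and put
\[
 V^k=\sum_{j\geq k}\cU_{(j)}V_0,\qquad k\in\Z.
\]
Then $\fg_jV^k\subset V^{k+j}$, and $V^k=V$ for $k\leq0$ by (a). For $k\geq0$ we have $V^k=\fu^kV$. Indeed, $\fu V^k\subset V^{k+1}$ gives one inclusion. The other holds because $\cU=U(\fu)U(\fm+\bar\fu)$ and $U(\fu)$ is generated by $\fg_1$. Consequently,
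\[
 J_P=\bigoplus_{k\geq0}\fu^kV/\fu^{k+1}V
\]
is a $\fg$-module in which $\fg_j$ acts with degree $j$. It is generated by the image of $V_0$ in $V/\fu V$.

\begin{proposition}[Degeneration of the associated variety]\label{prop:degeneration}
We have
\[
 \Lim_P\AV(V)\subset\AV(J_P).
\]
\end{proposition}

\begin{proof}
Consider the Rees module
\[
 R=\bigoplus_{k\in\Z}t^{-k}V^k\subset V[t,t^{-1}],
\]
on which $X\in\fg_j$ acts by $X*v=t^{-j}Xv$. It is a module over $\cU[t]$, generated by $V_0$. Multiplication by $t$ is injective, and $R/tR=J_P$. Filter $R$ by $R_m=\cU_m[t]*V_0$, so that $t$ has filtration degree zero. Let $\Sigma\subset\fg\times\C$ be the support of $\gr R$, and let $\Sigma_t$ be its fiber over $t$.

After inverting $t$, the module $\gr R$ becomes $(\gr V)[t,t^{-1}]$, with $X$ acting as $\rho_t^{-1}X$. Hence
\begin{equation}\label{eq:generic-fiber}
 \Sigma_t=\rho_t\AV(V),\qquad t\neq0,
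\end{equation}
and so $\Lim_P\AV(V)\subset\Sigma_0$.

We next bound $\Sigma_0$. The annihilator of $V$ is a two-sided ideal, hence a graded subspace of $\cU$. It therefore annihilates $R$, and $\Sigma_0\subset\cV(\pi)$. For $j\geq0$, $X\in\fg_{-j}$, and $v\in V_0$, we have
\[
 (X+t^{2j}\vartheta X)*v=t^j(X+\vartheta X)v\in R_0.
\]
Thus the symbol of $X+t^{2j}\vartheta X$ annihilates the generators of $\gr R$. Setting $t=0$, we see that $\Sigma_0$ is orthogonal to $(\fk\cap\fm)+\bar\fu$. In other words, $\Sigma_0\subset(\fp\cap\fm)+\bar\fu$. By Lemma~\ref{lem:limits} and (b), every irreducible component $Y$ of $\Lim_P\AV(V)$ is also an irreducible component of $\Sigma_0$.

Fix such a $Y$, and localize all graded modules at the generic point of $Y\times\{0\}$. If a map has kernel and cokernel of finite length after this localization, let $\chi$ be the length of the cokernel minus the length of the kernel. This index is additive under composition. Since $Y$ is a component of $\Sigma_0$, the localization of $\gr R/t\gr R$ has finite length. By \eqref{eq:generic-fiber}, the localization of $\gr R$ does not. It therefore has dimension one, with $t$ as a parameter, and the index of $t$ is its Hilbert--Samuel multiplicity. In particular,
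\begin{equation}\label{eq:index-positive}
 \chi(t:\gr R\to\gr R)>0.
\end{equation}

It remains to identify this index with the length of $\gr J_P$. Put
\[
 R'_m=\{v\in R:tv\in R_m\}.
\]
This is the filtration induced on the submodule $tR\simeq R$, so it is good. Hence $R_m\subset R'_m\subset R_{m+c}$ for some $c$ and all $m$. Multiplication by $t$ on $\gr R$ factors as
\[
 \gr R\xrightarrow{\ \iota\ }\gr'R\xrightarrow{\ \tau\ }\gr R,
\]
where $\iota$ is induced by the identity and $\tau$ is injective with cokernel $\gr J_P$.

We claim that $\chi(\iota)=0$. The good filtrations $R^{(i)}_m=R'_m\cap R_{m+i}$, for $0\leq i\leq c$, lead from $(R_m)$ to $(R'_m)$ and satisfy
\[
 R_m^{(i)}\subset R_m^{(i+1)}\subset R_{m+1}^{(i)}.
\]
It follows that the kernel and the cokernel of $\gr^{(i)}R\to\gr^{(i+1)}R$ are both isomorphic to $\bigoplus_mR^{(i+1)}_m/R^{(i)}_m$. This module is annihilated by $t$, since $tR'_m\subset R_m$. It is supported in $\Sigma$, since the support does not depend on the good filtration. Its localization therefore has finite length. Each of the $c$ maps has index zero, which proves the claim.

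By \eqref{eq:index-positive}, $\chi(\tau)>0$. Thus $\gr J_P$ does not vanish at the generic point of $Y$, and $Y\subset\AV(J_P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jacquet}]
We may assume that $P$ is standard. The image of $V_0$ generates $J_P$ over $\fg$ and generates $V/\fu V$ over $\fm$. Proposition~\ref{prop:degeneration} and \eqref{eq:av-restriction} give
\[
 \AV(V)\cap\fm\subset\AV(J_P)\cap\fm\subset\AV(V/\fu V).
\]
Conversely, filter $V$ by $\cU_mV_0$. Then $\gr(V/\fu V)$ is a quotient of $\gr V/\fu\gr V$. Both $\fk$ and $\fu$ act by zero on the latter module, so it is finitely generated over $S(\fm)$. Its support is
\[
 \AV(V)\cap\fp\cap(\fm+\fu)=\AV(V)\cap\fm.
\]
Hence $\AV(V/\fu V)=\AV(V)\cap\fm$. The theorem follows by applying (d) to $\pi$ and to the irreducible constituents of $\pi_P$.
\end{proof}

\section{Orders of poles and wave front sets}\label{sec:orders}

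We return to real Lie algebras. The upper bound for the order holds at every semisimple element. The matching lower bound at hyperbolic elements uses Proposition~\ref{prop:degeneration}.

\subsection{The upper bound}

For $s\in G$, let $\WF_s\subset\fg$ be the fiber at $s$ of the wave front set of $\theta_\pi$, with $0$ included. Here the cotangent bundle is trivialized by left translation. We use the basic properties of wave front sets from \cite[Chapter~VIII]{Hormander}.

\begin{proposition}\label{prop:upper}
For every semisimple $s\in G$,
\[
 \WF_s\subset\cV(\pi)\cap\fg_s
 \qquad\text{and}\qquad
 d_s(\pi)\leq\tfrac12\dim\WF_s.
\]
If $s$ is sufficiently close to $1$, then $\WF_s\subset\WF(\pi)$.
\end{proposition}

\begin{proof}
The annihilator of $V$ gives left-invariant differential equations for $\theta_\pi$, so $\WF_s\subset\cV(\pi)$. Put $\fl=\fg_s$ and $u(Y)=\theta_\pi(s\exp Y)$. Pulling back by the submersion \eqref{eq:submersion} shows that $\WF_s$ lies in $\fl$ and equals the fiber at $0$ of the wave front set of $u$. In particular, it is a union of nilpotent $L$-orbits.

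Suppose that $d=d_s(\pi)>0$, and write $N=N(\fl)$. Let $D$ be the discriminant of $\fl$, so that $|D|=|\varpi|^2$ on every Cartan subalgebra. The function $|D|^{-1/2}$ is locally integrable, by the Weyl integration formula and the boundedness of $\psi_\phi$. By \eqref{eq:numerator} and \eqref{eq:order-numerator},
\[
 |u(Y)|\lesssim\|Y\|^{N-d}|D(Y)|^{-1/2}
\]
near $0$, and $t^du(tY)$ converges on the regular set to a nonzero invariant function $u_0$, homogeneous of degree $-d$. The displayed majorant is also homogeneous of degree $-d$. If $\phi$ is a cutoff with small support, equal to $1$ near $0$, then dominated convergence gives $t^d(\phi u)(t\,\cdot)\to u_0$ as tempered distributions. Taking Fourier transforms,
\[
 \widehat{u_0}=\lim_{t\to0^+}t^{d-\dim\fl}\,\widehat{\phi u}(\cdot/t).
\]
If $\xi\in\fl\setminus\WF_s$, we can choose $\phi$ so that $\widehat{\phi u}$ decays rapidly on a conic neighborhood of $\xi$. Thus $\supp\widehat{u_0}\subset\WF_s$. Since $\widehat{u_0}$ has weight $d$, Lemma~\ref{lem:weight} gives $d\leq\frac12\dim\WF_s$.

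Suppose that the last assertion fails along a sequence $s_k=\exp Z_k$, with $Z_k\to0$ semisimple. After conjugating and passing to a subsequence, we may assume that the $Z_k$ lie in one Cartan subalgebra and have the same centralizer $\fm$. They still tend to $0$, because their root values and central components do. As $\fm$ has finitely many nilpotent orbits, a single $\xi\notin\WF(\pi)$ belongs to $\WF_{s_k}$ for infinitely many $k$. This is impossible, since the wave front set of $\theta_\pi$ is closed.
\end{proof}

\subsection{The lower bound at hyperbolic elements}

Let $\fh=\ft\oplus\fa$ be a maximally split Cartan subalgebra, with $\ft\subset\fk$. Put $J=J_{P_0}$ and $J^0=V/\fn V$. The space $J^0$ is finite-dimensional, and $J=U(\fn_\C)J^0$. Let $m_\nu$ be the dimension of the generalized $\fh$-weight space of weight $\nu$ in $J$. Osborne's conjecture, as proved by Hecht and Schmid \cite[Section~2 and Theorem~3.6]{HS}, says that
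\begin{equation}\label{eq:osborne}
 \theta_\pi(\exp(-X))=\Psi(X),\qquad
 \Psi(X):=\sum_\nu m_\nu e^{-\nu(X)}
 =\frac{\mathcal E(X)}{\prod_\alpha(1-e^{-\alpha(X)})},
\end{equation}
for $X\in\ft+\fa^+$ with $\exp X$ regular. Here $\alpha$ runs over the roots of $\fh$ in $\fn_\C$. The numerator $\mathcal E$ is a finite sum of exponentials, the Euler characteristic of the $\fn$-homology of $V$. The series converges absolutely, and equals the quotient, on all of $\ft+\fa^+$.

\begin{proposition}\label{prop:lower}
For every sufficiently small $Z\in\overline{\fa^+}$,
\[
 d_{\exp(-Z)}(\pi)\geq\tfrac12\dim\bigl(\WF(\pi)\cap\fg_Z\bigr).
\]
\end{proposition}

\begin{proof}
Put $\fm=\fg_Z$, and let $q$ denote the right-hand side. By (d) of Section~\ref{sec:jacquet}, the cone $\AV(V)\cap\fm_\C$ has complex dimension $q$. Its limit for $P_0$ has the same dimension. This limit lies in $\fm_\C$, and it lies in $\AV(J)$ by Proposition~\ref{prop:degeneration}. By \eqref{eq:av-restriction}, the $\fm$-module generated by $J^0$ is nonzero and has Gelfand--Kirillov dimension at least $q$. Thus
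\begin{equation}\label{eq:growth}
 \dim U_k(\fm_\C)J^0\gtrsim k^q,\qquad k\geq1,
\end{equation}
where $U_k$ denotes the standard filtration.

Every weight of $J$ differs from a weight of $J^0$ by a sum of roots, and roots are real on $\fa$. Hence $|\operatorname{Im}\nu(X)|\leq1$ for all weights $\nu$ of $J$ and all sufficiently small $X\in\fa$. For such $X\in\fa^+$,
\begin{equation}\label{eq:positivity}
 \operatorname{Re}\Psi(X)\geq\frac12\sum_\nu m_\nu e^{-\operatorname{Re}\nu(X)}.
\end{equation}
Fix $Y\in\fa^+$, and take $X=Z+tY$. Each weight of $U_k(\fm_\C)J^0$ is a weight of $J^0$ plus at most $k$ roots of $\fm$, and these roots vanish at $Z$. Such a weight satisfies $\operatorname{Re}\nu(Z+tY)\lesssim1+kt$. Taking $k=\lfloor1/t\rfloor$ in \eqref{eq:growth} and discarding the other terms in \eqref{eq:positivity}, we obtain
\begin{equation}\label{eq:ray}
 |\Psi(Z+tY)|\gtrsim t^{-q},\qquad t\to0^+.
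\end{equation}

If $G$ is not quasi-split, $Y$ is not regular, so one more step is needed. By \eqref{eq:osborne}, $\Psi(Z+X)$ is the quotient of a function analytic near $X=0$ by the product of the $n(\fm)$ roots of $\fh$ in $(\fn\cap\fm)_\C$. By \eqref{eq:ray}, this analytic function has order at most $n(\fm)-q$ at $0$. Therefore \eqref{eq:ray} holds for all $Y$ in a dense open subset of $\ft+\fa^+$. Choosing $Y$ regular gives $d_{\exp(-Z)}(\pi)\geq q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}]
For small semisimple $Z$ we have $\fg_{\exp Z}=\fg_Z$, so Proposition~\ref{prop:upper} gives \eqref{eq:orders}. A small hyperbolic element is conjugate to a small element of $-\overline{\fa^+}$, and Proposition~\ref{prop:lower} gives the equality. Scaling $Z$ does not change $\fg_Z$. Hence \eqref{eq:two-sided} follows from the local statement of Theorem~\ref{thm:criterion}.
\end{proof}

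\section{Explicit exponents}\label{sec:explicit}

\subsection{Reduction to the complex Lie algebra}

Let $G=\mathbf G(F)$ with $F=\R$ or $\C$, and put $f=[F:\R]$. If $F=\R$, then $\cO_\pi$ is the dense orbit of $\cV(\pi)$. If $F=\C$, that orbit is the product of $\cO_\pi$ with its complex conjugate, because it has a real point. In both cases
\[
 \cV(\pi)\cap\fg=\overline\cO_\pi\cap\fg.
\]
When $F=\C$, the set $\cO_\pi$ is a single $G$-orbit, and so $\WF(\pi)=\overline\cO_\pi$.

For a complex reductive subalgebra $\fl\subset\ug$, put
\[
 p(\fl)=\frac{\dim_\C\fl'+\rank\fl'}{\dim_\C(\overline\cO_\pi\cap\fl)}.
\]

\begin{lemma}[Reduction to simple factors]\label{lem:reduction}
Let $s\in G$ be semisimple, let $\fl=\ug_s$, and let $\fl_1,\ldots,\fl_k$ be the simple factors of $\fl'$. Then
\[
 \frac{\kappa(\fg_s)}{d_s(\pi)}\geq p(\fl)\geq\min_ip(\fl_i).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:kappa} and Proposition~\ref{prop:upper},
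\begin{equation}\label{eq:complex-bounds}
 2\kappa(\fg_s)\geq f(\dim_\C\fl'+\rank\fl'),\qquad
 2d_s(\pi)\leq f\dim_\C(\overline\cO_\pi\cap\fl).
\end{equation}
This gives the first inequality. A nilpotent element of $\fl_i$ can be contracted to $0$ by inner automorphisms of $\fl_i$. Hence $\overline\cO_\pi\cap\fl\subset\prod_i(\overline\cO_\pi\cap\fl_i)$. The numerator of $p(\fl)$ is additive over the simple factors, so the second inequality follows.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:split}, \ref{thm:gln}, and~\ref{thm:generic}}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
For semisimple $s$ near $1$, the centralizer $\ug_s$ is a Levi subalgebra. Theorem~\ref{thm:criterion} and Lemma~\ref{lem:reduction} show that the left-hand side of \eqref{eq:split} is at least the right-hand side.

Conversely, since $\mathbf G$ is split over $F$, every Levi subalgebra of $\ug$ is conjugate to $\fl=\ug_Z$ for an arbitrarily small hyperbolic $Z\in\fg$. The algebra $\fg_Z$ is split over $F$. Hence the first inequality in \eqref{eq:complex-bounds} is an equality for $s=\exp Z$. Every nilpotent orbit of $\fl$ meets the split form $\fg_Z$, and $\WF(\pi)=\overline\cO_\pi\cap\fg$. Therefore
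\[
 \dim(\WF(\pi)\cap\fg_Z)=f\dim_\C(\overline\cO_\pi\cap\fl).
\]
By Theorem~\ref{thm:orders}, the second inequality in \eqref{eq:complex-bounds} is also an equality. This proves \eqref{eq:split}.

Now suppose that the simple factors of $\ug$ are of type $A$, $C$, $D$, or $E_6$. Let $s$ be any semisimple element, and let $\fl_i$ be a simple factor of $\ug_s$. The roots of $\ug$ lying in the linear span of the roots of $\fl_i$ form the root system of a Levi subalgebra. Its derived algebra is simple, is again of one of these types, and contains $\fl_i$ as a subalgebra of maximal rank. By \cite{BdS}, a simple algebra of these types has no proper simple subalgebra of maximal rank. Thus $\fl_i$ is the derived algebra of a Levi subalgebra. Lemma~\ref{lem:reduction} and \eqref{eq:main} give $\eps(\pi)\geq\eps(\pi;1)$, and the opposite inequality is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gln}]
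Over both fields, nilpotent orbits of $\GL_n(F)$ are classified by Jordan type, and their closure order is the dominance order. Hence $\WF(\pi)=\overline\cO_\pi\cap\fg$, and Theorem~\ref{thm:split} applies. If $\nu_1=1$, both sides of \eqref{eq:gln} are infinite. Assume that $\nu_1\geq2$. By the second inequality of Lemma~\ref{lem:reduction}, we need only minimize $p(\mathfrak{gl}_m)$ over the corner subalgebras $\mathfrak{gl}_m$ with $2\leq m\leq n$.

Let $\nu|m$ be the partition formed by the first $m$ boxes of $\nu$, read row by row. Its partial sums are $\min\{m,n_k\}$. For a partition $\mu$ of $m$, comparison of partial sums shows that $(\mu,1^{n-m})$ is dominated by $\nu$ if and only if $\mu$ is dominated by $\nu|m$. Thus $\overline\cO_\pi\cap\mathfrak{gl}_m$ is the closure of the orbit of type $\nu|m$. Put
\[
 a(m)=\sum_jj\,(\nu|m)_j-1,\qquad b(m)=\binom{m+1}2-1.
\]
The orbit of type $\nu|m$ has dimension $2(b(m)-a(m))$, and therefore
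\[
 p(\mathfrak{gl}_m)-1=\frac{a(m)}{b(m)-a(m)}.
\]
For $m=n_k$, this is the $k$th term in \eqref{eq:gln}.

It remains to show that $a/b$ attains its minimum at one of the $n_k$. Let $c=\min_ka(n_k)/b(n_k)$. The function $a-cb$ is nonnegative at $1,n_1,\ldots,n_\ell$. Between consecutive points of this list, $a$ is affine and $b$ is convex, so $a-cb$ is concave. It is thus nonnegative for all $1\leq m\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
A simple algebra $\fl$ of rank $r'$ and Coxeter number $h'$ has dimension $r'(h'+1)$, and its nilpotent cone has dimension $r'h'$. Hence $p(\fl)\geq1+2/h'$.

If $\fl$ is a simple factor of a proper centralizer $\ug_s$, then $h'\leq h-1$. To see this, choose compatible positive systems. The highest root of $\fl$ has height at least $h'-1$ in $\ug$, and equality forces the simple roots of $\fl$ to be simple in $\ug$. If $h'\geq h$, this root must be the highest root of $\ug$, with equality of heights. Then every simple root of $\ug$ is a root of $\fl$, a contradiction. By Lemma~\ref{lem:reduction}, every $s$ with $\ug_s\neq\ug$ contributes at least $1+2/(h-1)$ to the minimum in \eqref{eq:main}.

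Let $r$ be the rank of $\ug'$. If $\pi$ is not generic, then $\dim_\C\cO_\pi\leq rh-2$. Since $h\geq r+1$,
\[
 p(\ug)\geq\frac{rh+2r}{rh-2}\geq1+\frac2{h-1},
\]
which proves the second assertion. If $\pi$ is generic, then $p(\ug)=1+2/h$. Moreover, $G$ is quasi-split, so $2\kappa(\fg)=f(rh+2r)$. Theorem~\ref{thm:orders} with $Z=0$ gives $2d_1(\pi)=frh$. The minimum in \eqref{eq:main} is therefore $1+2/h$, attained at $s=1$.
\end{proof}

\begin{remark}[Comparison with the bound $2/h$]
Proposition~\ref{prop:upper} gives $d_s(\pi)\leq n(\fg_s)$, and so
\[
 1+\eps(\pi)\geq\min_s\frac{\kappa(\fg_s)}{n(\fg_s)}
\]
for every $\pi$. Unlike \cite[Theorem~B]{GGH}, this bound depends on the real form. For $G=\mathrm{SO}(n,1)$, the noncompact part of $\fg_s'$ is zero or some $\mathfrak{so}(k,1)$ with $k\geq2$. The ratio is then at least $\bigl(\binom k2+1\bigr)/(k-1)\geq2$. Thus all characters of $\mathrm{SO}(n,1)$ are locally $L^p$ for $p<2$, whereas $2/h\to0$ as $n\to\infty$.
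\end{remark}

\begin{remark}[Elliptic elements]
The right-hand inequality in \eqref{eq:two-sided} can be strict. For an irreducible spherical principal series representation of $\mathrm{SO}(4,1)$, the right-hand side equals $7/3$. At a small rotation $s$ with $\fg_s=\mathfrak{so}(2)\oplus\mathfrak{so}(2,1)$, however, the induced character formula gives $d_s(\pi)=1$, while $\kappa(\fg_s)=2$. The threshold is therefore $2$, which is the left-hand side. We do not know whether the left-hand inequality in \eqref{eq:two-sided} is an equality for every real group. If so, $\eps(\pi;1)$ would always be determined by $\WF(\pi)$ alone.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS}
D. Barbasch and M. R. Sepanski, \emph{Closure ordering and the Kostant--Sekiguchi correspondence}, Proc. Amer. Math. Soc. \textbf{126} (1998), 311--317.

\bibitem{BV}
D. Barbasch and D. A. Vogan, \emph{The local structure of characters}, J. Funct. Anal. \textbf{37} (1980), 27--55.

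\bibitem{Bjork}
J.-E. Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lecture Notes in Math., vol. 1404, Springer, 1989, pp. 137--173.

\bibitem{BdS}
A. Borel and J. de Siebenthal, \emph{Les sous-groupes ferm\'es de rang maximum des groupes de Lie clos}, Comment. Math. Helv. \textbf{23} (1949), 200--221.

\bibitem{CG}
N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem{CM}
D. H. Collingwood and W. M. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem{ENV}
M. Emerton, D. Nadler, and K. Vilonen, \emph{A geometric Jacquet functor}, Duke Math. J. \textbf{125} (2004), 267--278.

\bibitem{Ginzburg}
V. Ginzburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. \textbf{84} (1986), 327--402.

\bibitem{GGH}
I. Glazer, J. Gordon, and Y. I. Hendel, \emph{Integrability and singularities of Harish-Chandra characters}, arXiv:2312.01591.

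\bibitem{GS}
D. Gourevitch and S. Sahi, \emph{Degenerate Whittaker functionals for real reductive groups}, Amer. J. Math. \textbf{137} (2015), 439--472.

\bibitem{HC57}
Harish-Chandra, \emph{Fourier transforms on a semisimple Lie algebra. I}, Amer. J. Math. \textbf{79} (1957), 193--257.

\bibitem{HC65}
Harish-Chandra, \emph{Invariant eigendistributions on a semisimple Lie group}, Trans. Amer. Math. Soc. \textbf{119} (1965), 457--508.

\bibitem{HS}
H. Hecht and W. Schmid, \emph{Characters, asymptotics and $\fn$-homology of Harish-Chandra modules}, Acta Math. \textbf{151} (1983), 49--151.

\bibitem{Hepp}
K. Hepp, \emph{Proof of the Bogoliubov--Parasiuk theorem on renormalization}, Comm. Math. Phys. \textbf{2} (1966), 301--326.

\bibitem{Hormander}
L. H\"ormander, \emph{The analysis of linear partial differential operators. I}, Springer, 1983.

\bibitem{Knapp}
A. W. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.

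\bibitem{Kostant}
B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978), 101--184.

\bibitem{Rossmann}
W. Rossmann, \emph{Picard--Lefschetz theory and characters of a semisimple Lie group}, Invent. Math. \textbf{121} (1995), 579--611.

\bibitem{SV}
W. Schmid and K. Vilonen, \emph{Characteristic cycles and wave front cycles of representations of reductive Lie groups}, Ann. of Math. (2) \textbf{151} (2000), 1071--1118.

\bibitem{Tsai}
C.-C. Tsai, \emph{On local integrability results for $p$-adic reductive groups}, arXiv:2604.15079.

\bibitem{Varadarajan}
V. S. Varadarajan, \emph{Harmonic analysis on real reductive groups}, Lecture Notes in Math., vol. 576, Springer, 1977.

\bibitem{Vogan78}
D. A. Vogan, \emph{Gelfand--Kirillov dimension for Harish-Chandra modules}, Invent. Math. \textbf{48} (1978), 75--98.

\bibitem{Vogan91}
D. A. Vogan, \emph{Associated varieties and unipotent representations}, Harmonic analysis on reductive groups, Progr. Math., vol. 101, Birkh\"auser, 1991, pp. 315--388.

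\bibitem{Wallach}
N. R. Wallach, \emph{Real reductive groups. I}, Academic Press, 1988.

\end{thebibliography}

\end{document}
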